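\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cN}{\mathcal N}
\newcommand{\cC}{\mathcal C}
\newcommand{\cX}{\mathcal X}
\newcommand{\cA}{\mathcal A}
\newcommand{\sW}{\mathsf W}
\newcommand{\sZ}{\mathsf Z}
\newcommand{\sO}{\mathsf O}
\newcommand{\no}[1]{{:}#1{:}}

\begin{document}
\title{The Coulomb logarithm and the Lenard--Balescu correction for dense gases of fermions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the time evolution of a homogeneous gas of $N\sim\hbar^{-3}$ fermions on the three-dimensional torus, in the mean-field scaling and with the unregularized Coulomb interaction. The initial state is quasi-free, with a smooth and linearly stable momentum distribution, and is stationary in Hartree--Fock theory. We prove that up to times $\hbar^{-\delta}$ the true momentum distribution drifts at the rate given by the quantum Lenard--Balescu collision operator, including dynamical screening and exchange. To leading order this is Landau's collision operator multiplied by the Coulomb logarithm. The proof compares a purification of the gas with exact bosons, on states with few excitations.
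\end{abstract}

\section{Introduction}

A basic prediction of plasma physics is that a gas of charged particles which is stationary in mean-field theory still evolves slowly, because of collisions. Landau \cite{La36} proposed a collision operator for this process. Its prefactor, the Coulomb logarithm, is a divergent integral over momentum transfers which has to be cut off at both ends. Lenard and Balescu \cite{Le60,B60} found that dynamical screening removes the divergence at small transfers. In the quantum version of their equation \cite{B61,WP62} the divergence at large transfers disappears as well. These derivations truncate the hierarchy of correlation functions, and their justification from Hamiltonian dynamics is a long-standing problem.

The rigorous results known to us concern regular potentials. For classical particles, Duerinckx \cite{D21} and Duerinckx and Saint-Raymond \cite{DSR21} identified the Lenard--Balescu operator as the first correction to mean-field theory, on time scales which are small powers of $N$. These works are the closest to ours. For the Landau equation there is a consistency result \cite{BPS13}. For quantum particles, collision terms were obtained term by term in perturbation theory \cite{BCEP08}, and at weak coupling near the Fermi ball \cite{CC23}. With Coulomb forces even the mean-field approximation is delicate. In the scaling considered here, the derivation of the Hartree--Fock equation in \cite{PRSS17} is conditional, and the one in \cite{CLS21} needs a cutoff or a vanishing time interval. See \cite{NN26} for the classical problem. We know of no derivation of a Coulomb collision term, or of the Coulomb logarithm, from many-body dynamics. The goal of this paper is to give one for fermions, on time scales of the kind treated in \cite{D21,DSR21}.

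We consider spinless fermions on $(\R/2\pi\Z)^3$ with the Hamiltonian
\begin{equation}\label{eq:H}
H=\sum_{p\in\Z^3}\frac{\hbar^2|p|^2}{2}a_p^*a_p+\frac{\hbar^3}{2}\sum_{k,p,q\in\Z^3}v_k\,a^*_{p+k}a^*_{q-k}a_qa_p,
\qquad v_k=\frac{g}{|k|^2},\quad v_0=0,
\end{equation}
where $g>0$ is fixed. The time evolution is $e^{-itH/\hbar}$. The initial state is the gauge-invariant quasi-free state with $\langle a_p^*a_q\rangle=\delta_{p,q}f(\hbar p)$, for a fixed profile $f$. The mean number of particles is then of order $N=\hbar^{-3}$, and \eqref{eq:H} is in the mean-field scaling. Let $n_p(t)$ be the expectation of $a_p^*a_p$ at time $t$. Hartree--Fock theory gives $n_p(t)=f(\hbar p)$ for all $t$.

For a test function $\varphi$, the Landau collision term for fermions is
\begin{equation}\label{eq:Landau}
\cC^{\rm L}(\varphi)=-\frac{\pi^2g^2}{2}\iint\frac{(\nabla\varphi(\xi)-\nabla\varphi(\eta))\cdot P_{\xi-\eta}\big(\tilde f(\eta)\nabla f(\xi)-\tilde f(\xi)\nabla f(\eta)\big)}{|\xi-\eta|}\,d\xi\,d\eta .
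\end{equation}
Here $\tilde f=f(1-f)$, and $P_u$ is the projection onto the plane orthogonal to $u$. We will show that
\begin{equation}\label{eq:headline}
\sum_p\varphi(\hbar p)\big(n_p(t)-f(\hbar p)\big)=t\log(1/\hbar)\,\cC^{\rm L}(\varphi)+O(1+t),\qquad 0\le t\le\hbar^{-\delta}.
\end{equation}
Theorem \ref{result}, our main result, also identifies the term of order $t$ and leaves a bounded error. We stress that we do not reach the kinetic time $N/\log N$, at which $f$ should change by an amount of order one. The derivation of the kinetic equation on that scale remains open.

The proof is based on bosonization. This method was developed for the correlation energy \cite{BNPSS20,CHN24,BLPS26}, and for the dynamics near the Fermi ball with regular potentials \cite{BNPSS22}. We use the version of Fournais, Ruba and Solovej \cite{FRS24}. They construct a linear map $\Phi$ from exact bosons to fermions which approximately intertwines the two Hamiltonians. Its errors are small in $N$ but grow rapidly with the number of bosons. This is harmless, because $\Phi$ is only used on trial states with few excitations. Three new points arise in our setting.

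First, a gas with a smooth profile is not close to a Slater determinant. We purify it by the Araki--Wyss construction \cite{AW64}, as in \cite{BJPSS16}, and evolve the two copies in opposite directions. The cancellation between the copies is strong enough that the purified state has few excitations.

Second, the part of the interaction which creates excitations has norm of order $\hbar^{-1/2}$ even on the vacuum. We therefore apply $\Phi$ to time-integrated observables, which are much smaller.

Third, the left hand side of \eqref{eq:headline} is a tiny change in a sum of order $N$, so the trial state must be extremely accurate. We define it by adding to the true generator an absorbing potential which removes states with many excitations. Bosonization then shows that almost nothing is absorbed.

\section{Statement of the main result}

We assume that
\begin{equation}\label{eq:f}
f\ge0,\qquad \sqrt f\in\mathcal S(\R^3),\qquad \sup f<1 .
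\end{equation}
Let $\check f(y)=\int f(\xi)e^{iy\cdot\xi}d\xi$. For $k\ne0$ and $\operatorname{Im}z\le0$ the dielectric function is
\begin{equation}\label{eq:eps}
\varepsilon_\hbar(k,z)=1-\int_0^\infty R_k(s)e^{-izs}ds,\qquad R_k(s)=-g\,\frac{\sin(\hbar s|k|^2/2)}{\hbar|k|^2/2}\,\check f(sk).
\end{equation}
For $\hbar=0$ we put $R_k(s)=-gs\check f(sk)$. We impose the Penrose stability condition
\begin{equation}\label{eq:Penrose}
\varepsilon_0(k,z)\ne0\qquad\text{for all }k\in\Z^3\setminus\{0\},\ \operatorname{Im}z\le0 .
\end{equation}
An example is $f(\xi)=(1+e^{\xi\cdot B\xi-b})^{-1}$, with $b\in\R$ and a positive definite matrix $B$. Its marginals are even and strictly unimodal, so \eqref{eq:Penrose} holds for every $g>0$ by Penrose's criterion \cite{P60}. In this example $\cC^{\rm L}\neq0$ unless $B$ is a multiple of the identity.

We describe a collision by its incoming momenta $\xi_1=\xi$, $\xi_2=\xi+\kappa+\kappa'$ and its outgoing momenta $\xi_3=\xi+\kappa$, $\xi_4=\xi+\kappa'$. It conserves energy if $\kappa\cdot\kappa'=0$. With $f_i=f(\xi_i)$ and $\varphi_i=\varphi(\xi_i)$, let
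\[
\Gamma(\xi,\kappa,\kappa')=(\varphi_3+\varphi_4-\varphi_1-\varphi_2)\big[f_1f_2(1-f_3)(1-f_4)-f_3f_4(1-f_1)(1-f_2)\big].
\]
The quantum Lenard--Balescu collision term with exchange is $\cC_\hbar(\varphi)=\sum_{k\neq0}\cC_k+\cC^{\rm ex}$, where
\begin{align}
\cC_k&=\frac{\pi v_k^2}{2\hbar^2}\iint\frac{\Gamma(\xi,\hbar k,\kappa')\,\delta(k\cdot\kappa')}{|\varepsilon_\hbar(k,k\cdot\xi+\hbar|k|^2/2)|^2}\,d\xi\,d\kappa',\label{eq:Ck}\\
\cC^{\rm ex}&=-\frac{\pi g^2}{2}\iiint\frac{\Gamma(\xi,\kappa,\kappa')}{|\kappa|^2|\kappa'|^2}\,\delta(\kappa\cdot\kappa')\,d\xi\,d\kappa\,d\kappa' .\label{eq:Cex}
\end{align}
The sum over $k$ and the integrals converge absolutely, see below.

\begin{thm}\label{result}
There is a universal $\delta>0$ with the following property. Assume \eqref{eq:f} and \eqref{eq:Penrose}, and let $\varphi\in\mathcal S(\R^3)$ be real. Then for all sufficiently small $\hbar$ and all $0\le t\le\hbar^{-\delta}$,
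\begin{equation}\label{eq:main}
\Big|\sum_{p\in\Z^3}\varphi(\hbar p)\big(n_p(t)-f(\hbar p)\big)-t\,\cC_\hbar(\varphi)\Big|\le C,
\end{equation}
where $C$ depends only on $f,g,\varphi$. Moreover,
\begin{equation}\label{eq:log}
\cC_\hbar(\varphi)=\log(1/\hbar)\,\cC^{\rm L}(\varphi)+O(1).
\end{equation}
\end{thm}

No smallness of $g$ is needed, $f$ need not be close to equilibrium, and there is no averaging in time.

There is also a version for a non-degenerate gas. Replace $f$ by $\vartheta f$ and $g$ by $g/\vartheta$, where $\hbar^\delta\le\vartheta\le1$. This does not change $\varepsilon_\hbar$, and Theorem \ref{result} holds uniformly in $\vartheta$. Indeed, powers of $\vartheta^{-1}$ are absorbed by the symbol $\lesssim$ used below, and in all other estimates each factor $g$ comes with a factor $f$. For $\vartheta\to0$, \eqref{eq:Landau} becomes the classical Landau collision term. We write the proof for $\vartheta=1$.

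\section{Proof}

Throughout, $\hbar$ is small and
\[
T=\hbar^{-\delta},\qquad\lambda=\hbar^{-1/100},\qquad M=\lambda^4 .
\]
Momentum transfers with $|k|\le\lambda$ are called soft and the others hard. The corresponding parts of a sum over $k$ carry superscripts $<$ and $>$.

We write $X\lesssim Y$ if $X\le CT^{C_0}Y$, with a numerical exponent $C_0$ independent of $\delta$. In particular $\log(1/\hbar)\lesssim1$. Only finitely many such exponents occur, and $\delta$ is chosen so that $T^{C_0}\le\lambda^{1/4}$ for all of them. The symbol $\mu(\xi)$ stands for a bound $C_n\langle\xi\rangle^{-n}$ valid for every $n$, and may change from line to line.

Let $\ell(\Delta)=\min\{T,|\Delta|^{-1}\}$. For $k\neq0$ and $y\in\R$ we have
\begin{equation}\label{eq:lattice}
\hbar^3\sum_p\mu(\hbar p)\,\ell(\hbar k\cdot p+y)\lesssim|k|^{-1}+\hbar .
\end{equation}
To see this, sum first over a coordinate $p_i$ with $|k_i|\ge|k|/2$. The argument of $\ell$ runs through an arithmetic progression with step at least $\hbar|k|/2$, so this sum is at most $CT+C\log(1/\hbar)/(\hbar|k|)$ times a weight decaying in the other coordinates.

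For functions on $[0,\infty)$ put $\|F\|_k=\int_0^\infty(1+|k|s)^2|F(s)|\,ds$. This norm is submultiplicative under convolution.

\begin{lem}\label{lem:resolvent}
The solution of $r_k=R_k+R_k*r_k$ satisfies $\|r_k\|_k\le C|k|^{-2}$. Hence for real $\omega$,
\[
\varepsilon_\hbar(k,\omega)^{-1}=1+\int_0^\infty r_k(s)e^{-i\omega s}ds=1+O(|k|^{-2}).
\]
\end{lem}
\begin{proof}
Since $|R_k(s)|\le gs|\check f(sk)|$, we have $\|R_k\|_k\le C|k|^{-2}$. For large $k$ the Neumann series converges. For the finitely many other $k$ we use the weighted Paley--Wiener theorem \cite[Chapter 4]{GLS90}: if $\|R\|_k<\infty$ and $\int_0^\infty R(s)e^{-izs}ds\neq1$ for $\operatorname{Im}z\le0$, then the resolvent has finite norm. By \eqref{eq:Penrose} this applies at $\hbar=0$. The conclusion persists for small $\hbar$, because $R_k$ is norm continuous in $\hbar$.
\end{proof}

\begin{proof}[Proof of \eqref{eq:log}]
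Both factors in $\Gamma$ vanish at $\kappa=0$ and at $\kappa'=0$. This gives the convergence of \eqref{eq:Cex} and
\begin{equation}\label{eq:Cabs}
\hbar^{-2}v_k^2\iint|\Gamma(\xi,\hbar k,\kappa')|\,\delta(k\cdot\kappa')\,d\xi\,d\kappa'\le C\min\{|k|^{-3},\hbar^{-2}|k|^{-5}\}.
\end{equation}
So up to $O(1)$ we may keep only $|k|\le1/\hbar$ and, by Lemma \ref{lem:resolvent}, replace $\varepsilon_\hbar$ by $1$. With $\eta=\xi+\kappa'$ and $|\kappa|\le1$,
\[
\Gamma=-\big[\kappa\cdot(\nabla\varphi(\xi)-\nabla\varphi(\eta))\big]\big[\kappa\cdot(\tilde f(\eta)\nabla f(\xi)-\tilde f(\xi)\nabla f(\eta))\big]+O\big(|\kappa|^3\mu(\xi)\mu(\eta)\big).
\]
The remainder contributes $O(1)$. After integration over $\xi,\eta$, the main term gives a smooth function of $k$ which is homogeneous of degree $-3$. Its sum differs from its integral by $O(1)$. Finally,
\[
\int_{1\le|k|\le1/\hbar}|k|^{-4}\,k\otimes k\;\delta(k\cdot u)\,dk=\pi\log(1/\hbar)\,|u|^{-1}P_u. \qedhere
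\]
\end{proof}

We turn to the many-body problem. Until \eqref{eq:reduction} we set $v_k=0$ for $|k|>k_{\max}$, where $k_{\max}>\lambda$. This makes the interaction bounded for bounded particle number. None of our estimates depends on $k_{\max}$.

Let $c_p,h_p$ be two anticommuting families of fermionic annihilation operators with vacuum $\Omega$, and let $\cN=\sum_p(c_p^*c_p+h_p^*h_p)$ be the number of excitations. With $f_p=f(\hbar p)$, $w_p=\sqrt{f_p}$ and $u_p=\sqrt{1-f_p}$, we put
\[
a_p=u_pc_p+w_ph_p^*,\qquad\tilde a_p=u_ph_p-w_pc_p^* .
\]
These are again two anticommuting families of fermionic operators. The change of variables is unitarily implemented, since $\sum_p w_p^2<\infty$. On the algebra of the $a_p$, the vector $\Omega$ gives our initial state. Let
\[
L=\hbar^{-1}(H[a]-H[\tilde a]),\qquad\cX=\sum_p\varphi(\hbar p)a_p^*a_p .
\]
Since $H[\tilde a]$ commutes with $H[a]$ and $\cX$, the sum $\sum_p\varphi(\hbar p)n_p(t)$ is the expectation of $\cX$ in $e^{-itL}\Omega$.

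For $k\neq0$ introduce
\[
b^*_{k,p}=c^*_{p+k}h^*_p,\qquad\alpha_{k,p}=u_{p+k}w_p,\qquad\beta_{k,p}=w_{p+k}u_p .
\]
Then
\begin{equation}\label{eq:split}
\begin{aligned}
a^*_{p+k}a_p&=\alpha_{k,p}b^*_{k,p}+\beta_{k,p}b_{-k,p+k}+u_{p+k}u_p\,c^*_{p+k}c_p-w_{p+k}w_p\,h_p^*h_{p+k},\\
\tilde a^*_p\tilde a_{p+k}&=\beta_{k,p}b^*_{k,p}+\alpha_{k,p}b_{-k,p+k}+u_{p+k}u_p\,h_p^*h_{p+k}-w_{p+k}w_p\,c^*_{p+k}c_p .
\end{aligned}
\end{equation}
In each line we call the first two operators pairs of type $b$, and the last two pairs of type $d$. Normal ordering with respect to $\Omega$ gives $L=L_0+W$, where
\[
L_0=\sum_p\frac{\hbar|p|^2}2(c_p^*c_p-h_p^*h_p),\qquad W=W_x+W_{bb}+W_{bd}+W_{dd}.
\]
The exchange term is $W_x=\sum_p x_p(c_p^*c_p-h_p^*h_p)$, with $x_p=-\hbar^2\sum_kv_kf_{p+k}=O(\hbar)$. The other terms are sums of quartic monomials
\begin{equation}\label{eq:monomial}
\sum_{k\ne0,p,q}K(k,p,q)\,\no{\pi_{k,p}\,\pi'_{-k,q}},
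\end{equation}
where $\pi,\pi'$ are pairs of the indicated types. The four fermionic operators in \eqref{eq:monomial} are called legs. Their momenta are $p+k,p,q-k,q$. Conjugation with $e^{isL_0}$ multiplies $K$ by $e^{is\Delta}$, where
\[
\Delta=\omega_{k,p}+\omega_{-k,q}=\hbar k\cdot(p-q+k),\qquad\omega_{k,p}=\hbar k\cdot(p+k/2).
\]

We say that $K$ is of \emph{Coulomb type} if $|K|\lesssim\hbar^2|k|^{-2}\sigma\sigma'$. Here $\sigma=\mu(\hbar p)+\mu(\hbar p+\hbar k)$ if $\pi$ is of type $b$, $\sigma=1$ if it is of type $d$, and similarly for $\sigma'$. All kernels in $W_{bb},W_{bd},W_{dd}$ are of Coulomb type.

For a set $S$ of legs of any normally ordered monomial, let $\|K\|_S$ be the norm of its kernel as a matrix whose columns are indexed by $S$ and whose rows are indexed by the other legs. We write $\cA$ for the set of annihilation legs and $\|K\|_2$ for the $\ell^2$ norm.

\begin{lem}\label{lem:Wick}
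\begin{enumerate}
\item A normally ordered monomial of degree $d$ has norm at most $C\|K\|_{\cA}(n+1)^{d/2}$ on the sector $\cN=n$.
\item For $d=4$ its norm there is also at most $C\|K\|_2(n+1)$.
\item If legs $J\subset\cA$ of $K$ are contracted with creation legs of a kernel $Z$, the result has norm, in the sense of part 1, at most $\min\{\|K\|_\cA,\|K\|_{\cA\setminus J}\}\|Z\|_2$.
\item Let $K$ be of Coulomb type. Then $\|K\|_S\lesssim\hbar^{1/2}$ in the following two cases.

(i) $S$ or its complement is a single leg, and the pair not containing that leg is of type $b$.

(ii) $S$ has one leg from each pair, and the bound on $K$ contains a factor $\langle\hbar p_i\rangle^{-2}$ for the momentum $p_i$ of some leg, or is a sum of such bounds. In this case the matrix is block diagonal, and each block has $\ell^2$ norm $\lesssim\hbar^{1/2}$.
\end{enumerate}
\end{lem}
\begin{proof}
1. The column formed by all products of $j$ annihilation operators has norm at most $n^{j/2}$.

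2. This is the argument of \cite{Be62,C24}. By Cauchy--Schwarz, monomials of degree at most two have norm at most $C\|K\|_2(n+1)^{1/2}$. For a cubic monomial $B$ we use $B^*B\le B^*B+BB^*$. By Wick's theorem the uncontracted terms on the right cancel. Undoing the normal ordering in the others leaves a linear combination of sums $\sum_JB_J^*B'_J$, where $B_J,B'_J$ arise from $B$ by freezing at least one leg. So cubic monomials obey the same bound. A quartic monomial, or its adjoint, is a sum of cubic monomials times single annihilation operators. One more application of Cauchy--Schwarz gives the claim.

3. The contracted kernel is a composition of $K$ and $Z$, tensored with identities. We may let $Z$ act first, or let $K$ act first with $J$ regarded as output legs. Every matrix norm of $Z$ is at most $\|Z\|_2$.

4. In case (i), momentum conservation shows that $\|K\|_S^2$ is the supremum of $\sum|K|^2$ with the single leg fixed. In case (ii) the blocks are labelled by the conserved sum or difference of the two momenta in $S$, and $k,p_i$ are coordinates on a block. In both cases we obtain the bound $\hbar^4\sum_k|k|^{-4}\sum_p\langle\hbar p\rangle^{-4}\le C\hbar$.
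\end{proof}

For operators we write $B=O(F(\cN))$ if $B$ changes $\cN$ by at most a fixed amount and its norm on the sector $\cN=n$ is $\lesssim F(n)$ for all $n\le2M^2$. For the slowly varying $F$ used below, such bounds pass to adjoints, products and quadratic forms. Since $\hbar^{1/2}\lambda^2M^8\le\lambda^{-1}$, Lemma \ref{lem:Wick} shows that
\begin{equation}\label{eq:small}
\text{a monomial of degree $\le8$ with }\|K\|_\cA\lesssim\lambda^2\hbar^{1/2}\text{ is }O(\lambda^{-1}).
\end{equation}
In particular $W_x$ and $W_{bd}$ are $O(\lambda^{-1})$.

Now let $\mathsf b_{k,p}$ be exact bosonic annihilation operators, and let $\langle\cdot\rangle_B$ be their vacuum expectation. We consider constants plus quadratic expressions of the form \eqref{eq:monomial} in $\mathsf b^*_{k,p}$ and $\mathsf b_{-k,p+k}$. The linear map $\Phi$ puts such an expression in normal order and then replaces $\mathsf b$ by $b$. It intertwines the commutators with $\mathsf L_0=\sum\omega_{k,p}\mathsf b^*_{k,p}\mathsf b_{k,p}$ and $L_0$ exactly. The same holds for $\mathsf N=2\sum\mathsf b^*_{k,p}\mathsf b_{k,p}$ and $\cN$.

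Let $\mathsf l_{k,p}$ and $\mathsf r_{k,p}$ be the type $b$ parts of the two lines of \eqref{eq:split}, with $\mathsf b$ in place of $b$. Let $\mathsf l_k$ and $\mathsf r_k$ be their sums over $p$. Then
\[
W_{bb}=\Phi\sW,\qquad\sW=\frac{\hbar^2}{2}\sum_kv_k\,\no{\mathsf l_k^*\mathsf l_k-\mathsf r_k^*\mathsf r_k}.
\]
By \eqref{eq:f}, $|\alpha_{k,p}-\beta_{k,p}|\le C\min\{1,\hbar|k|\}\sigma$. So the two copies partly cancel, and the kernels of $\sW$ satisfy
\begin{equation}\label{eq:gain}
|K|\le C\hbar^2|k|^{-2}\min\{1,\hbar|k|\}\,\sigma\sigma',\qquad\text{hence}\quad\|K(k,\cdot,\cdot)\|_2\le C|k|^{-1}.
\end{equation}

We call a quadratic expression $\sZ$ \emph{admissible} if its kernels $Z$ are of Coulomb type and $\|Z\max_i\langle\hbar p_i\rangle^2\|_2\lesssim1$, where $p_i$ are the momenta of the legs.

\begin{lem}\label{lem:intertwine}
If $\sZ$ is admissible, then
\begin{equation}\label{eq:intertwine}
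[W,\Phi\sZ]=\Phi[\sW^<,\sZ]+\langle\Omega,[\Phi\sW^>,\Phi\sZ^>]\Omega\rangle+O(\lambda^{-1}(\cN+1)).
\end{equation}
If $\mathsf Y$ has kernels of Coulomb type with $\sup_k\|Y(k,\cdot,\cdot)\|_2\lesssim\lambda^{-1}$, then
\begin{equation}\label{eq:hardcomm}
[\Phi\mathsf Y,\Phi\sZ]=\langle\Omega,[\Phi\mathsf Y,\Phi\sZ]\Omega\rangle+O(\lambda^{-1}(\cN+1)).
\end{equation}
\end{lem}
\begin{proof}
We may drop the constant term of $\sZ$. Then $\Phi\sZ=O(\cN+1)$ by Lemma \ref{lem:Wick}.2, which disposes of $W_x$ and $W_{bd}$. The other commutators are expanded by Wick's theorem, and the uncontracted terms cancel. We discuss the products with $\Phi\sZ$ on the right. The opposite order follows by taking adjoints.

For $W_{dd}$, move a factor $\langle\hbar p_i\rangle^{-2}$ from $Z$ to a contracted leg of $W_{dd}$. Parts 3 and 4(ii) of Lemma \ref{lem:Wick} and \eqref{eq:small} give $O(\lambda^{-1})$.

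Next let $Y$ be any kernel of Coulomb type with two pairs of type $b$, and let $J$ be the set of its contracted legs. If $J$ contains exactly one leg of some pair, then so does $\cA\setminus J$. Such terms are $O(\lambda^{-1})$, again by parts 3 and 4. If $J$ is one pair, the result is a quartic monomial with $\ell^2$ norm at most $\sup_k\|Y(k,\cdot,\cdot)\|_2\|Z\|_2$. If $J$ consists of both pairs, the result is a constant. Together with part 2 this proves \eqref{eq:hardcomm}. By \eqref{eq:gain}, it applies to $\mathsf Y=\sW^>$.

For $\mathsf Y=\sW^<$, the terms in which whole pairs of $Y$ are contracted with whole pairs of $Z$ add up to $\Phi[\sW^<,\sZ]$. In the remaining terms a pair of $Y$ is contracted with legs from two different pairs of $Z$. Since its momentum transfer is soft, only $O(\lambda^3)$ of the blocks of $Z$ from part 4(ii) contribute. The result has $\ell^2$ norm $\lesssim\|Y\|_2\lambda^{3/2}\hbar^{1/2}\lesssim\lambda^2\hbar^{1/2}$, and \eqref{eq:small} applies.

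Finally, $\langle\Omega,[\Phi\sW^>,\Phi\sZ^<]\Omega\rangle$ contains only contractions of this last kind, with the roles of the two kernels reversed. So it is $\lesssim\lambda^{3/2}\hbar^{1/2}$.
\end{proof}

We will use two bosonic observables, which represent the time derivatives of $\cN$ and $\cX$. The first is $\sO_\cN=i[\sW,\mathsf N]$. To define the second, put $\varphi_{k,p}=\varphi(\hbar p+\hbar k)-\varphi(\hbar p)$ and note that
\[
i[L,\cX]=-\frac{i\hbar^2}{2}\sum_{k,p,q}v_k(\varphi_{k,p}+\varphi_{-k,q})\,a^*_{p+k}a^*_{q-k}a_qa_p .
\]
This equals its normally ordered form, since $\varphi_{k,p}+\varphi_{-k,q}=0$ for $q=p+k$. Let $\sO_\cX$ be
\[
-i\hbar^2\sum_{k,p}v_k\varphi_{k,p}\,\no{\mathsf l_k^*\,\mathsf l_{k,p}}
\]
with the hard terms of the form $\mathsf b^*\mathsf b$ deleted. Both observables, and also the deleted terms, satisfy \eqref{eq:gain}. Lemma \ref{lem:Wick} gives
\begin{equation}\label{eq:derivatives}
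i[L,\cN]=\Phi\sO_\cN+O(\lambda^{-1}),\qquad i[L,\cX]=\Phi\sO_\cX+O(\lambda^{-1}(\cN+1)^2).
\end{equation}
For the terms of type $dd$ in $i[L,\cX]$, the decay required in part 4(ii) is provided by $\varphi$.

Let $\sO$ be either of the two observables, and let $\sO(s)$ be its Heisenberg evolution under $\mathsf L_0+\sW^<$. In particular the hard modes evolve freely. For $0\le t\le\tau\le T$ define
\[
\sZ_t=\int_0^{\tau-t}\sO(s)\,ds,\qquad\chi_t=\langle\Omega,i[\Phi\sW^>,\Phi\sZ_t^>]\Omega\rangle .
\]
For operators on the fermionic space we write $DB=\partial_tB+i[L,B]$.

\begin{lem}\label{lem:corrector}
$\sZ_t$ is admissible, $|\langle\sZ_t\rangle_B|+|\chi_t|\lesssim1$, and
\begin{equation}\label{eq:corrector}
D\Phi\sZ_t=-\Phi\sO+\chi_t+O(\lambda^{-1}(\cN+1)).
\end{equation}
The same identity holds with $\sZ_t^>,\sO^>$ in place of $\sZ_t,\sO$. Moreover, $\Phi\sZ_t^>=O(\lambda^{-1/2}(\cN+M))$.
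\end{lem}
\begin{proof}
The kernels of $\sO$, the soft kernels of $\sW$, and the kernels of the terms $\mathsf b^*\mathsf b^*$ and $\mathsf b\mathsf b$ in $\sW^>$ are all bounded by
\[
\bar K=\hbar^2|k|^{-2}\min\{1,\hbar|k|\}\big(\mu(\hbar p)\mu(\hbar q)+\mu(\hbar p+\hbar k)\mu(\hbar q-\hbar k)\big).
\]
We claim that
\begin{equation}\label{eq:smoothing}
\sum_{k,p,q}\bar K^2\ell(\Delta)\lesssim1,\qquad\sum_{k,p,q}\bar K^2\ell(\Delta)^2\max_i\langle\hbar p_i\rangle^4\lesssim1 .
\end{equation}
By symmetry it suffices to consider the first term in $\bar K$. For $|k|\le1/\hbar$, \eqref{eq:lattice} bounds both sums over $p,q$ by $\lesssim|k|^{-3}$. Let $|k|>1/\hbar$. If $|p-q|\le|k|/2$, then $|\Delta|\ge\hbar|k|^2/2$. Otherwise $\mu(\hbar p)\mu(\hbar q)$ supplies any power of $\langle\hbar k\rangle^{-1}$, and we use \eqref{eq:lattice}. In both cases the sums over $p,q$ are $\lesssim\hbar^{-1}|k|^{-4}$. Summation over $k$ gives \eqref{eq:smoothing}.

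The hard kernels of $\sZ_t$ are bounded by $2\bar K\ell(\Delta)$, so $\sZ_t^>$ is admissible. The number $\chi_t$ is a sum of full contractions. Since $\Delta$ is unchanged when the legs $p+k$ and $q-k$ are interchanged, Cauchy--Schwarz and \eqref{eq:smoothing} give $|\chi_t|\lesssim1$.

For soft $k$, put $\mathsf x_p^\pm=\mathsf b^*_{k,p}\pm\mathsf b_{-k,p+k}$ and $\gamma_p^\pm=\alpha_{k,p}\pm\beta_{k,p}$. The Heisenberg equations are
\begin{equation}\label{eq:linear}
\dot{\mathsf x}_p^\pm=i\omega_{k,p}\mathsf x_p^\pm+i\hbar^2v_k\gamma_p^\mp\sum_q\gamma_q^\pm\mathsf x_q^\pm .
\end{equation}
Since $\gamma_p^+\gamma_p^-=f_p-f_{p+k}$, the sum $\sum_q\gamma_q^\pm\mathsf x_q^\pm(s)$ solves a Volterra equation with kernel
\[
i\hbar^2v_k\sum_p(f_p-f_{p+k})e^{is\omega_{k,p}}=R_k(s)+O(\hbar^\infty),\qquad0\le s\le T .
\]
The equality follows by Poisson summation, because $s|k|\le T\lambda\le\hbar^{-1/2}$. By Lemma \ref{lem:resolvent}, the resolvent of this kernel is $r_k+O(\hbar^\infty)$ on $[0,T]$. Hence the propagator of \eqref{eq:linear} differs from the free one by a matrix with entries $\lesssim\hbar^3|k|^{-1}\mu(\hbar p)\mu(\hbar q)$. It follows that the soft kernels of $\sZ_t$ satisfy
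\[
|Z|\lesssim\bar K\big(\ell(\Delta)+|k|^{-1}\big).
\]
Since $\sum_{p,q}\bar K^2\le C|k|^{-2}$, this bound and \eqref{eq:smoothing} show that $\sZ_t^<$ is admissible and that $\sum\bar K|Z|\lesssim1$.

By construction $\partial_t\sZ_t+i[\mathsf L_0+\sW^<,\sZ_t]=-\sO$, separately for the soft and hard parts. The vacuum expectation of this identity gives $|\partial_t\langle\sZ_t\rangle_B|=|\langle[\sW^<,\sZ_t^<]\rangle_B|\lesssim1$. Applying $\Phi$ to it and using \eqref{eq:intertwine} gives \eqref{eq:corrector}.

For the last claim write $\Phi\sZ_t^>=B+B^*$, where $B$ raises $\cN$ by four. By \eqref{eq:gain} and \eqref{eq:hardcomm}, $[B^*,B]=O(1+\lambda^{-1}\cN)$. If $\nu_n$ is the squared norm of $B$ on the sector $\cN=n$, this gives $\nu_n-\nu_{n-4}\lesssim1+\lambda^{-1}n$. Hence $\nu_n\lesssim\lambda^{-1}(n+M)^2$.
\end{proof}

We now define the trial state. Let $\Pi$ be the projection onto $\cN\le M^2$, let $j=300$, and let
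\begin{equation}\label{eq:trial}
i\partial_t\psi_t=(\Pi L\Pi-iA)\psi_t,\qquad\psi_0=\Omega,\qquad A=\lambda^2(\cN/M)^j .
\end{equation}
The propagator of this equation is a contraction on the range of $\Pi$. From now on all operators are compressed to that range, where they are bounded in the interaction picture of $L_0$.

The compression affects our commutators only through the part of $W$ which changes $\cN$. This part is $O(\hbar^{-1/2}(\cN+1))$, by \eqref{eq:gain} and Lemma \ref{lem:Wick}.2. So $D\Phi\sZ_t$ and $D\Phi\sZ_t^>$ acquire an additional term of norm at most $\hbar^{-1}$, supported in $\cN>M^2/2$. The same holds for $D\cX$, with a larger power of $\hbar^{-1}$.

\begin{lem}\label{lem:few}
For $0\le t\le T$ we have $\|1(\cN>M^2/2)\psi_t\|=O(\hbar^\infty)$ and
\[
\|(\cN+1)^j\psi_t\|\lesssim1,\qquad\|A\psi_t\|\le\hbar^{11},\qquad\|e^{-itL}\Omega-\psi_t\|\le\hbar^{10}.
\]
\end{lem}
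\begin{proof}
We use Lemma \ref{lem:corrector} with $\sO=\sO_\cN$.

We first show that the absorption confines $\psi_t$. Take $\tau=T$ and $B_t=\cN+M+\Phi\sZ_t^>$. The last term is $O(\lambda^{-1/2}(\cN+M))$. By \eqref{eq:derivatives} and \eqref{eq:corrector}, the hard terms cancel in $DB_t$. What remains is $\Phi\sO_\cN^<$, whose kernels have $\ell^2$ norm at most $C\lambda^{1/2}$, together with $\chi_t$ and the error terms. Since $A\ge\hbar^{-2}$ for $\cN>M^2/2$, we get
\[
DB_t=O\big(\lambda^{-1/2}(A+\lambda^2)(\cN+M)\big).
\]
Thus for every fixed $m$, with expectations in $\psi_t$,
\begin{align*}
\frac d{dt}\langle B_t^m\rangle&=\langle D(B_t^m)\rangle-2\operatorname{Re}\langle B_t^mA\rangle\\
&\le\big\langle(\cN+M)^m\big(o(1)(A+\lambda^2)-2A\big)\big\rangle\le\lambda^2(2M)^m .
\end{align*}
The last step holds because $A\ge\lambda^2$ for $\cN\ge M$. Also $\langle B_t^m\rangle=(1+o(1))\langle(\cN+M)^m\rangle$. As $m$ is arbitrary,
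\begin{equation}\label{eq:confined}
\|1(\cN>M\lambda^{1/j})\psi_t\|=O(\hbar^\infty).
\end{equation}

Next we improve this bound. For $\tau\le T$ let
\[
\mathcal L_t=\cN+\Phi\sZ_t+\int_t^\tau\chi_s\,ds .
\]
Then $\mathcal L_\tau=\cN$ and $\mathcal L_t=O(\cN+1)$. On $\cN\le2M\lambda^{1/j}$ the increments of $A$ are at most $C\lambda^3/M=C\lambda^{-1}$. So on these sectors
\[
D\mathcal L_t+[A,\mathcal L_t]=O(\lambda^{-1}(\cN+1)).
\]
On the others this operator is bounded by a power of $\hbar^{-1}$. The vector $\mathcal L_t^j\psi_t$ solves \eqref{eq:trial} with the source $i(D(\mathcal L_t^j)+[A,\mathcal L_t^j])\psi_t$. Duhamel's formula and \eqref{eq:confined} give
\[
\|\cN^j\psi_\tau\|\lesssim1+\lambda^{-1}\sup_{t\le T}\|(\cN+1)^j\psi_t\| .
\]
Taking the supremum over $\tau$ and absorbing the last term proves $\|(\cN+1)^j\psi_t\|\lesssim1$.

Consequently $\|A\psi_t\|\lesssim\lambda^2M^{-j}=\hbar^{11.98}$. Finally, $\|e^{-itL}\Omega-\psi_t\|$ is at most the time integral of $\|A\psi_s\|+\|(1-\Pi)W\psi_s\|$, and the second term is $O(\hbar^\infty)$ by \eqref{eq:confined}.
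\end{proof}

From here on $\sZ_t$ and $\chi_t$ refer to $\sO=\sO_\cX$. By \eqref{eq:derivatives}, \eqref{eq:corrector} and Lemma \ref{lem:few},
\[
\Big|\frac d{dt}\langle\psi_t,(\cX+\Phi\sZ_t)\psi_t\rangle-\chi_t\Big|\lesssim\lambda^{-1}.
\]
We have $\|\cX\psi_t\|\le C\hbar^{-3}$. Also $\|\cX e^{-itL}\Omega\|\le C\hbar^{-3}$, because $\sum_pa_p^*a_p$ is conserved. So we may replace $\psi_\tau$ by the true state, and obtain
\begin{equation}\label{eq:reduction}
\Big|\sum_p\varphi(\hbar p)\big(n_p(\tau)-f_p\big)-\int_0^\tau\langle\sO_\cX^<(t)\rangle_B\,dt-\int_0^\tau\chi_t\,dt\Big|\lesssim\lambda^{-1}.
\end{equation}

We can now let $k_{\max}\to\infty$. For each particle number the Hamiltonians converge on their common domain $H^2$, since the Coulomb potential is square integrable. Hence the evolutions converge strongly, and the first sum in \eqref{eq:reduction} converges by dominated convergence. So does $\chi_t$, by \eqref{eq:smoothing}. It remains to evaluate the two integrals. For the first one we follow the fluctuation calculation of plasma physics \cite{LP81}.

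\begin{lem}\label{lem:soft}
We have $\int_0^\tau\langle\sO_\cX^<(t)\rangle_B\,dt=\tau\sum_{0<|k|\le\lambda}\cC_k+O(1)$, uniformly in $\tau\le T$.
\end{lem}
\begin{proof}
Normal ordering changes $-i\varphi_{k,p}\mathsf l_k^*\mathsf l_{k,p}$ by an imaginary constant, and $\sO^<_\cX$ is self-adjoint. Therefore
\[
\langle\sO_\cX^<(t)\rangle_B=\sum_{0<|k|\le\lambda}I_k(t),\qquad I_k(t)=\hbar^2v_k\operatorname{Im}\sum_p\varphi_{k,p}\langle\mathsf l_k(t)^*\,\mathsf l_{k,p}(t)\rangle_B .
\]
By \eqref{eq:linear}, $\dot{\mathsf l}_{k,p}=i\omega_{k,p}\mathsf l_{k,p}+i\hbar^2v_k(f_p-f_{p+k})\mathsf l_k$. At time zero, $\langle\mathsf l_{k,p}^*\mathsf l_{k,q}\rangle_B=\alpha_{k,p}^2\delta_{p,q}$.

We solve this equation as in Lemma \ref{lem:corrector} and replace all sums over $p$ by integrals, at the cost of $O(\hbar^\infty)$. Write $\alpha(\xi),\beta(\xi),\varphi_k(\xi),\omega(\xi)$ for $\alpha_{k,p},\beta_{k,p},\varphi_{k,p},\omega_{k,p}$ as functions of $\xi=\hbar p$. Put
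\[
S(s)=\frac{iv_k}{\hbar}\int\varphi_k(\eta)(\alpha^2-\beta^2)(\eta)\,e^{is\omega(\eta)}d\eta .
\]
The same formula without $\varphi_k$ gives $R_k(s)$. The result is
\begin{multline*}
I_k(t)=\frac{v_k}{\hbar}\operatorname{Im}\int\alpha(\xi)^2\,\overline{\Big(1+\int_0^tr_k(s)e^{-is\omega(\xi)}ds\Big)}\\
\times\Big(\varphi_k(\xi)+\int_0^t(S+S*r_k)(s)e^{-is\omega(\xi)}ds\Big)d\xi+O(\hbar^\infty).
\end{multline*}
We have $|\varphi_k|\le C\hbar|k|$, $\|S\|_k\le C\hbar/|k|$ and $\|r_k\|_k\le C|k|^{-2}$. Extending the $s$-integrals to infinity thus changes $I_k(t)$ by at most $C|k|^{-3}(1+|k|t)^{-2}$. The integral of this bound over $t$ is $C|k|^{-4}$, which is summable.

With $\varepsilon=\varepsilon_\hbar(k,\omega(\xi))$, the extended expression is
\begin{align*}
&\frac{v_k}{\hbar}\int\frac{\alpha(\xi)^2}{|\varepsilon|^2}\operatorname{Im}\Big(\varepsilon\,\varphi_k(\xi)+\int_0^\infty S(s)e^{-is\omega(\xi)}ds\Big)d\xi\\
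&\quad=\frac{\pi v_k^2}{\hbar^2}\iint\frac{\alpha(\xi)^2(\alpha^2-\beta^2)(\eta)}{|\varepsilon|^2}\big(\varphi_k(\eta)-\varphi_k(\xi)\big)\,\delta(k\cdot(\xi-\eta))\,d\xi\,d\eta .
\end{align*}
Symmetrizing in $\xi,\eta$ and putting $\eta=\xi+\kappa'$ gives $\cC_k$.
\end{proof}

\begin{lem}\label{lem:hard}
We have $\big|\int_0^\tau\chi_t\,dt-\tau\sum_{|k|>\lambda}\cC_k-\tau\cC^{\rm ex}\big|\lesssim\lambda^{-1}$ for $\tau\le T$.
\end{lem}
\begin{proof}
Let $\Lambda_+=\alpha_{k,p}\alpha_{-k,q}$, $\Lambda_-=\beta_{k,p}\beta_{-k,q}$ and $v_k^>=v_k1(|k|>\lambda)$. The coefficients of $\frac12\mathsf b^*_{k,p}\mathsf b^*_{-k,q}$ in $\sW^>$ and $\sZ_t^>$ are
\[
\hbar^2v_k^>(\Lambda_+-\Lambda_-)\qquad\text{and}\qquad-i\hbar^2v_k^>(\varphi_{k,p}+\varphi_{-k,q})\Lambda_+\int_0^{\tau-t}e^{is\Delta}ds .
\]
With $k'=q-p-k$ we have $b^*_{k,p}b^*_{-k,q}=-b^*_{k',p}b^*_{-k',q}$ and $\Delta=-\hbar k\cdot k'$. The direct and exchange contractions give
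\[
\chi_t=\hbar^4\sum_{k,p,q}v_k^>(v_k^>-v_{k'}^>)(\Lambda_+-\Lambda_-)\Lambda_+(\varphi_{k,p}+\varphi_{-k,q})\int_0^{\tau-t}\cos(s\Delta)\,ds .
\]
Symmetrizing under $(k,p,q)\mapsto(-k,p+k,q-k)$ replaces $(\Lambda_+-\Lambda_-)\Lambda_+$ by $\frac12(\Lambda_+^2-\Lambda_-^2)$. Let $\bar\Gamma(\kappa,\kappa')=\int\Gamma\,d\xi$ and $F(\Delta)=\int_0^\tau(\tau-s)\cos(s\Delta)\,ds$. Poisson summation in $p$ gives
\begin{equation}\label{eq:Born}
\int_0^\tau\chi_t\,dt=\frac\hbar2\sum_{k,k'}v_k^>(v_k^>-v_{k'}^>)\,\bar\Gamma(\hbar k,\hbar k')\,F(\hbar k\cdot k')+O(\hbar^\infty).
\end{equation}
The function $\bar\Gamma$ is symmetric and vanishes to second order at $\kappa=0$ and at $\kappa'=0$. It is bounded, together with all derivatives, by $\mu(\kappa+\kappa')+\mu(\kappa-\kappa')$.

We use the following summation formula. Let $\hbar^{1/10}\le\theta\le1$, and let $G_k$, $k\neq0$, be real functions with $\|\partial^aG_k\|_{L^1}\le C_a\theta^{-|a|}\rho_k$ for all $a$, where $\rho_k\le C\hbar^{-2}|k|^{-4}$. Then
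\begin{multline}\label{eq:Poisson}
\Big|\sum_k\Big(\hbar^3\sum_{k'}G_k(\hbar k')F(\hbar k\cdot k')-\pi\tau\int G_k(\kappa')\delta(k\cdot\kappa')\,d\kappa'\Big)\Big|\\
\lesssim\sum_k\frac{\rho_k}{\theta^2|k|^2}+\frac{\hbar^2}{\theta^3}.
\end{multline}
Indeed, $|\check G_k(y)|\le\rho_k\mu(\theta y)$, and by Poisson summation the first term in the bracket is
\[
\operatorname{Re}\sum_{m\in\Z^3}\int_0^\tau(\tau-s)\,\check G_k(sk+2\pi m/\hbar)\,ds .
\]
The term $m=0$ differs from $\pi\tau\int G_k\,\delta(k\cdot\kappa')\,d\kappa'$ by at most $\int_0^\infty s|\check G_k(sk)|\,ds\le C\rho_k(\theta|k|)^{-2}$. For $m\neq0$, the region $s|k|\le\pi|m|/\hbar$ contributes $O(\hbar^\infty)$. In the complementary region $\rho_k\le C\hbar^2s^4|m|^{-4}$, while $\sum_k\mu(\theta(sk+2\pi m/\hbar))\le C(1+(\theta s)^{-3})$. Summing over $m$ and integrating over $s$ proves \eqref{eq:Poisson}.

For the direct term in \eqref{eq:Born} we take $G_k=\frac12\hbar^{-2}(v_k^>)^2\bar\Gamma(\hbar k,\cdot)$, with $\theta=1$ and
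\[
\rho_k=\hbar^{-2}|k|^{-4}\min\{1,\hbar^2|k|^2\}\,1(|k|>\lambda).
\]
The error is $\lesssim\lambda^{-1}$, and the main term is $\tau\sum_{|k|>\lambda}\cC_k$ with $\varepsilon_\hbar$ replaced by $1$. By Lemma \ref{lem:resolvent} and \eqref{eq:Cabs}, restoring $\varepsilon_\hbar$ costs at most $C\tau\lambda^{-2}$.

The exchange term is
\[
-\frac{g^2\hbar^5}2\sum_{|k|,|k'|>\lambda}E(\hbar k,\hbar k')F(\hbar k\cdot k'),\qquad E=\frac{\bar\Gamma}{|\kappa|^2|\kappa'|^2},
\]
and $|E|\le\langle\kappa\rangle^{-4}(\mu(\kappa+\kappa')+\mu(\kappa-\kappa'))$. Let $\theta=\hbar^{1/10}$. Let $E_\theta$ be $E$ times smooth cutoffs in $\kappa/\theta$ and $\kappa'/\theta$, which vanish on the unit ball and equal one outside the ball of radius two. Since $|F|\le T\ell$, \eqref{eq:lattice} shows that replacing $E$ by $E_\theta$ costs $\lesssim\hbar^2\sum_{0<|k|\le2\theta/\hbar}|k|^{-1}\lesssim\theta^2$.

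Now apply \eqref{eq:Poisson} to $G_k=-\frac12g^2\hbar^2E_\theta(\hbar k,\cdot)$, with $\rho_k=\hbar^2\langle\hbar k\rangle^{-4}$. The error is $\lesssim\hbar\theta^{-2}$, and the main term is
\[
-\frac{\pi g^2\tau}2\,\hbar^3\sum_k\int E_\theta(\hbar k,\kappa')\,\delta(\hbar k\cdot\kappa')\,d\kappa' .
\]
This is a Riemann sum for a function of $\kappa=\hbar k$ whose gradient is bounded by $\theta^{-2}\mu(\kappa)$. Replacing it by the integral costs at most $C\tau\hbar\theta^{-2}$. Removing the cutoffs costs at most $C\tau\theta^2$ and gives $\tau\cC^{\rm ex}$. All these errors are $\lesssim\lambda^{-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{result}]
Insert Lemmas \ref{lem:soft} and \ref{lem:hard} into \eqref{eq:reduction}. By the choice of $\delta$, every error which is $\lesssim\lambda^{-1}$ tends to zero, uniformly in $\tau\le\hbar^{-\delta}$. Only the bounded error of Lemma \ref{lem:soft} remains, which proves \eqref{eq:main}. The expansion \eqref{eq:log} was proved above.
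\end{proof}

\end{document}
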